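\documentclass[oneside,abstract=true]{scrartcl}

\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\setlist[enumerate]{label=\alph*)}

\newcommand{\C}{\mathcal C}
\newcommand{\Spc}{\mathcal S}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\NN}{\mathbb N}
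\newcommand{\FF}{\mathbb F}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Uniqueness of Goodwillie calculus and calculi beyond the Taylor tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study functor calculus axiomatically, without reference to indexing diagrams: a calculus is a family of left exact localizations of functor categories that commutes with changes of variable.
We prove that, apart from two degenerate cases, the calculi preserving filtered colimits are exactly Goodwillie's $n$-excisive approximations combined with smashing localizations of the derivatives.
Among all calculi other than the identity there is a finest one, given by infinite cubes.
Lastly we show that it sees strictly more than the Taylor tower, which answers a question of Anel, Biedermann, Finster, and Joyal, and we construct continuum many calculi in between.
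\end{abstract}

\tableofcontents

\section{Introduction}

Goodwillie's calculus \cite{Goo92,Goo03} attaches to a functor $F$ its \emph{Taylor tower}
\[ F \longrightarrow \cdots \longrightarrow P_2F \longrightarrow P_1F \longrightarrow P_0F , \]
in which $P_nF$ is the universal functor under $F$ that takes strongly cocartesian $(n+1)$-cubes to cartesian ones.
We refer to \cite{AC20} for an overview, and to \cite[Section 6]{HA} for the $\infty$-categorical form of the theory used here.

Stoll \cite{Sto} asked whether the cubes are essential, and whether other diagrams could lead to approximations that retain more information.
He constructed approximations $P_\sigma$ for certain maps of posets $\sigma$, called \emph{shapes}, and assembled them into the \emph{Taylor graph}.
He then showed that the part of this graph given by finite non-inane shapes has the same limit as the Taylor tower.
However, no result about a particular class of diagrams can rule out that some other construction yields a different theory.
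In this paper we therefore drop the diagrams and keep only the formal properties of the approximations.

\begin{definition*}
A \emph{calculus} assigns to each small $\infty$-category $\C$ with finite colimits and a terminal object a left exact localization $L$ of the $\infty$-category of functors from $\C$ to spaces, such that $L(F\circ G)\simeq (LF)\circ G$ under $F \circ G$ whenever $G$ preserves pushouts and terminal objects.
It is \emph{finitary} if $L$ preserves filtered colimits.
\end{definition*}

Each $P_n$ is a finitary calculus, and so is $P_\sigma$ for each finite full shape $\sigma$.
There are also two degenerate examples, the identity and the \emph{trivial} calculus $LF=*$.
Although the definition mentions neither cubes nor a notion of degree, it forces both.

\begin{introtheorem}\label{thm:A}
The finitary calculi other than the two degenerate ones are in bijection with the finite sequences $\ell_1,\dots,\ell_n$, for $n\ge0$, of non-zero smashing localizations of spectra such that $\ell_{m+1}$-local implies $\ell_m$-local.
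The local functors of the calculus belonging to such a sequence are the $n$-excisive ones whose $m$-th derivatives are $\ell_m$-local for $1 \le m\le n$.

In particular, $P_n$ is the only finitary calculus that fixes $Y\mapsto\Omega^\infty\Sigma^\infty Y^{\wedge n}$ and sends $Y\mapsto\Omega^\infty\Sigma^\infty Y^{\wedge(n+1)}$ to the terminal functor.
\end{introtheorem}

\noindent (This is Theorem~\ref{thm:classification} together with Corollary~\ref{cor:unique}.)
So the only freedom left in the choice of a finitary calculus is a change of coefficients.
More generally we show that any non-degenerate calculus acts on polynomial functors through a sequence of Bousfield localizations of the derivatives.

Chromatic localizations of Taylor towers have long been studied; see \cite{Kuh}.
The closest earlier classification that we know of is due to Arone, Barthel, Heard, and Sanders \cite{ABHS}, who determine the thick tensor ideals of compact $d$-excisive functors from finite spectra to spectra.
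In their work the setting is stable and the degree is bounded from the outset.
Anel, Biedermann, Finster, and Joyal \cite{ABFJ23,ABFJ26} give general constructions of left exact localizations which recover the $P_n$; Theorem~\ref{thm:A} is a converse to results of this kind.

Next we give up filtered colimits.
There is still a bound on what a calculus can see.

\begin{introtheorem}\label{thm:B}
There is a finest calculus $P_\omega$ other than the identity.
Its local functors are those that are excisive for one, or equivalently every, infinite cube.
Excision for any non-inane full shape, of any cardinality, implies this condition.
\end{introtheorem}

\noindent (See Theorem~\ref{thm:finest} and Propositions~\ref{prop:sheaf} and~\ref{prop:shapes}.)
We call these functors \emph{$\omega$-excisive}.
They have appeared before.
Eldred \cite{Eld} used the associated cosimplicial construction to compute the limit of the Taylor tower of an analytic functor.
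Joyal \cite{Joy}, reporting on joint work with Anel, Biedermann, and Finster, announced that the functors on finite spaces satisfying infinite excision form the classifying $\infty$-topos of $\infty$-connected objects.
What is new in Theorem~\ref{thm:B} is their universal role.

It was left open in \cite{Joy} whether this $\infty$-topos is equivalent to that of formal Goodwillie towers.
If it were, Theorem~\ref{thm:B} would show that no calculus other than the identity detects anything that the Taylor tower misses.
Our third result is that it is not.

\begin{introtheorem}\label{thm:C}
There is a non-terminal $\omega$-excisive functor $F$ from finite spaces to spaces with $P_nF\simeq *$ for all $n$.
Moreover there are pairwise distinct calculi $P_{\nu(s)}$, indexed by the real numbers $s>0$, that prolong the Taylor tower:
\[ P_\omega\longrightarrow P_{\nu(s')}\longrightarrow P_{\nu(s)}\longrightarrow\cdots\longrightarrow P_2\longrightarrow P_1\longrightarrow P_0 \qquad (s<s'). \]
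\end{introtheorem}

\noindent (See Corollaries~\ref{cor:flat} and~\ref{cor:many}.)
It follows that, once infinite shapes are allowed, the limit of the Taylor graph differs from that of the Taylor tower (Corollary~\ref{cor:graph}).
The calculus $P_{\nu(s)}$ arises from Goodwillie's iterative construction of $P_n$ by letting the cubes grow, with one of dimension about $k^s$ in the $k$-th step.
The functor $F$ plays the part of $e^{-1/x^2}$, and the $P_{\nu(s)}$ distinguish such flat functors by their rate of decay, much as the Gevrey classes do in analysis.
We obtain $F$ from a sequential colimit of homogeneous functors of degrees $1,2,4,\dots$, and its non-triviality is a statement of Borsuk--Ulam type.

\paragraph{Structure of this paper.}
Section~\ref{sec:notation} fixes notation and Section~\ref{sec:calculi} introduces calculi.
In Section~\ref{sec:infinite} we treat infinite cubes, prove Theorem~\ref{thm:B}, and show that a finitary calculus is the identity or has finite degree.
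In Section~\ref{sec:finite} we classify the calculi of finite degree and prove Theorem~\ref{thm:A}.
Section~\ref{sec:beyond}, which does not depend on Section~\ref{sec:finite}, contains the proof of Theorem~\ref{thm:C}.
The results from the literature that we rely on are stated in Appendix~\ref{sec:facts}.

\section{Notation and conventions}\label{sec:notation}

We work with $\infty$-categories throughout.
Localizations are accessible and are regarded as endofunctors.
A \emph{local equivalence} is a map inverted by the localization.

\begin{notation}
We write $\Spc$ and $\Sp$ for the $\infty$-categories of spaces and spectra, and $\Fin$ and $\Fin_*$ for those of finite spaces and finite pointed spaces.
We set $h_X=\Map(X,-)$.
Restriction along a functor $G$ is denoted by $G^*$, and its left adjoint by $G_!$.
\end{notation}

\begin{definition}
A \emph{domain} is a small $\infty$-category with finite colimits and a terminal object $*$.
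A functor between domains is \emph{admissible} if it preserves pushouts and terminal objects.
\end{definition}

\begin{notation}
For an object $X$ of a domain $\C$ and $U\in\Fin$, the \emph{join} $X\star U$ is the pushout of $X\leftarrow X\otimes U\to *\otimes U$.
Equivalently it is the colimit in $\C_{X/}$ of the constant $U$-indexed diagram with value $X\to *$.
Thus $X\star\emptyset\simeq X$, and $X\to X\star U$ factors through $*$ if $U$ is non-empty.
The join is admissible in each variable, and $G(X\star U)\simeq G(X)\star U$ for admissible $G$.
Following Goodwillie we set
\[ T_nF(X)=\lim_{\emptyset\ne U\subseteq\{0,\dots,n\}}F(X\star U) \]
and write $t_n\colon F\to T_nF$ for the canonical map, so that $P_nF=\colim_k T_n^kF$.
\end{notation}

\begin{notation}
A functor on a domain $\C$ is \emph{reduced} if it preserves terminal objects.
For $F\colon\C\to\Spc$ and $x\in F(*)$, let $F_x$ be the fiber over $x$ of the map from $F$ to the constant functor $F(*)$.
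It is reduced, and $F\simeq\colim_{x\in F(*)}F_x$.
For $X\in\C$, let $j_X\colon\Fin_*\to\C$ be the admissible functor that forgets the base point and then applies $X\star-$.
We set
\[ F_{X,x}=F_x\circ j_X\colon\Fin_*\longrightarrow\Spc \]
and call the spectra $\partial_m(F_{X,x})$ of Fact~\ref{fact:layers} the \emph{$m$-th derivatives} of $F$.
A map $f\colon F\to F'$ induces maps $f_x\colon F_x\to F'_{f(x)}$ and $f_{X,x}=f_x\circ j_X$.
\end{notation}

\begin{notation}
For a spectrum $A$, let $\mu_m(A)\colon\Fin_*\to\Sp$ be the functor $Y\mapsto A\otimes\Sigma^\infty Y^{\wedge m}$.
For $m\ge1$ it is $m$-homogeneous, and $\partial_m\mu_m(A)$ is a sum of $m!$ copies of $A$.
\end{notation}

\section{Calculi}\label{sec:calculi}

\begin{definition}
A \emph{calculus} $L$ consists of a left exact localization of $\Fun(\C,\Spc)$, again denoted by $L$, for each domain $\C$, such that $G^*$ preserves local objects and local equivalences for each admissible functor $G$.
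\begin{enumerate}
\item It is \emph{trivial} if $LF\simeq *$ for all $F$, and \emph{proper} if it is neither trivial nor the identity.
\item It is \emph{finitary} if local functors are closed under filtered colimits.
\item It has \emph{degree at most $n$} if all local functors are $n$-excisive.
\item It is \emph{finer} than a calculus $L'$ if each $L'$-local functor is $L$-local. In this case there is a canonical map $LF\to L'F$ under $F$.
\end{enumerate}
\end{definition}

\begin{example}
By Fact~\ref{fact:Pn}, each $P_n$ is a finitary calculus.
So is the localization $P_\sigma$ of \cite[Theorem A]{Sto} for a finite full shape $\sigma$: it is a sequential colimit of finite limits of restrictions along functors $-\star U$ with $U$ a finite space.
\end{example}

\begin{remark}
A calculus determines a notion of local functor with any target $\mathcal D$, by requiring $\Map(D,F(-))$ to be local for all $D\in\mathcal D$.
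Excision conditions are detected in the same way, which is why we only consider functors to spaces.
Orthogonal calculus and embedding calculus have sources of a different kind and are not covered by our definition.
\end{remark}

\begin{lemma}\label{lem:whitehead}
Let $\C$ be a domain with initial object $\emptyset$, and $L$ a left exact localization of $\Fun(\C,\Spc)$.
Assume that $A(\emptyset)$ is non-empty whenever $LA\simeq*$.
Then each local equivalence is an equivalence at $\emptyset$.
\end{lemma}

\begin{proof}
Let $f\colon F\to F'$ be a local equivalence.
Since $h_\emptyset$ is terminal, a point of $F'(\emptyset)$ is a map $*\to F'$.
The fiber $A$ of $f$ over it satisfies $LA\simeq*$ by left exactness, so $f(\emptyset)$ is surjective on components.
The iterated diagonals of $f$ are local equivalences as well.
Hence all iterated diagonals of $f(\emptyset)$ are surjective on components, which means that its fibers are weakly contractible.
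\end{proof}

\begin{lemma}\label{lem:constant}
Let $L$ be a non-trivial calculus.
Then constant functors are local, each local equivalence is an equivalence at $*$, and $(LF)_{X,x}\simeq L(F_{X,x})$.
\end{lemma}

\begin{proof}
Consider $L$ on the terminal domain $\Delta^0$, where it is a localization of $\Spc$.
Suppose that it inverts $\emptyset\to*$.
As $\C\to\Delta^0$ is admissible, the same then holds on each domain $\C$.
By base change all maps $\emptyset\to F$ are inverted, so $L$ is trivial.
This is excluded, and so Lemma~\ref{lem:whitehead} shows that $L$ is the identity on $\Delta^0$.
The first two statements follow by restricting along the admissible functors $\C\to\Delta^0$ and $*\colon\Delta^0\to\C$.
Left exactness now gives $(LF)_x\simeq L(F_x)$, and $L$ commutes with $j_X^*$.
\end{proof}

\section{Infinite cubes}\label{sec:infinite}

In this section we construct the calculus $P_\omega$ and compare all other calculi to it.

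\subsection{Sheaves}

\begin{definition}
Let $\C$ be a domain.
A monomorphism in $\Fun(\C,\Spc)$ is \emph{dense} if it is an equivalence at $*$.
A functor is a \emph{sheaf} if it is local with respect to all dense monomorphisms.
\end{definition}

Dense monomorphisms are stable under base change, and each of them is a colimit of its base changes to functors $h_X$.
The dense subobjects of $h_X$ are exactly the non-empty ones, and they are the covering sieves of a Grothendieck topology on $\C^{\mathrm{op}}$, the atomic topology.
By Fact~\ref{fact:loc} there is thus a left exact localization $P_\omega$ whose local objects are the sheaves.

The following criterion will be our way of recognizing sheaves.

\begin{lemma}\label{lem:retraction}
Let $I$ be a small category and $D\colon I^{\triangleleft}\to\Fun(\C,\C)$ a diagram that sends the cone point to the identity.
Assume that $X\to D_i(X)$ factors through $*$ for all $i\in I$ and $X\in\C$.
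Set $TF=\lim_{i\in I}F\circ D_i$.
If the canonical map $t_F\colon F\to TF$ has a retraction $\rho$, then $F$ is a sheaf.
\end{lemma}

\begin{proof}
Let $u\colon R\to H$ be a dense monomorphism.
Then $Tu$ is a monomorphism, and a point of $TH(X)$ lies in its image if all of its components lie in the subspaces $R(D_iX)$.
Each map $H(X)\to H(D_iX)$ factors through $H(*)\simeq R(*)$.
So there is $l\colon H\to TR$ with $Tu\circ l\simeq t_H$, and since $Tu$ is a monomorphism we also have $l\circ u\simeq t_R$.
Define $\phi\colon\Map(R,F)\to\Map(H,F)$ by $\phi(g)=\rho\circ Tg\circ l$.
Naturality of $t$ provides homotopies
\[ \phi(g)\circ u\simeq\rho\circ Tg\circ t_R\simeq g
\qquad\text{and}\qquad
\phi(g'\circ u)\simeq\rho\circ Tg'\circ t_H\simeq g' , \]
natural in $g$ and $g'$.
Hence $\phi$ is inverse to restriction along $u$.
\end{proof}

\begin{definition}
Let $S$ be an infinite set.
Given maps $(X\to Y_s)_{s\in S}$ in $\C$ and a finite subset $U\subseteq S$, write $Y_U$ for the coproduct in $\C_{X/}$ of the $Y_s$ with $s\in U$.
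A functor $F$ is \emph{$S$-excisive} if, for each such family, the map $F(X)\to\lim_UF(Y_U)$ is an equivalence, where $U$ ranges over the non-empty finite subsets of $S$.
It is \emph{$\omega$-excisive} if it is $\NN$-excisive.
\end{definition}

For $\C=\Fin$, a result of the following kind was announced in \cite{Joy}.

\begin{proposition}\label{prop:sheaf}
Let $S$ be an infinite set.
A functor $F\colon\C\to\Spc$ is $S$-excisive if and only if it is a sheaf.
\end{proposition}

\begin{proof}
If all $Y_s$ are terminal, then $Y_U=X\star U$.
So an $S$-excisive functor is a sheaf by Lemma~\ref{lem:retraction}.

For the converse we have to show that $P_\omega$ inverts $q\colon K=\colim_Uh_{Y_U}\to h_X$.
The fiber of $q$ over a map $X\to Z$ is $\colim_U\prod_{s\in U}\Map_{X/}(Y_s,Z)$, which is the join of the spaces $\Map_{X/}(Y_s,Z)$ for $s\in S$.
If $X\to Z$ factors through $*$, then these infinitely many spaces are non-empty, and their join is contractible.
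So $q$ becomes an equivalence after base change to the dense subobject $R\subseteq h_X$ of those maps that factor through $*$.
As $P_\omega$ inverts $R\to h_X$ and $R\times_{h_X}K\to K$, it inverts $q$.
\end{proof}

\begin{notation}
Let $J_n=\colim_{\emptyset\ne U\subseteq\{0,\dots,n\}}h_U$ and $J=\colim_nJ_n$, as functors $\Fin\to\Spc$.
The space $J_n(V)$ is the join of $n+1$ copies of $V$.
Hence $J(V)$ is empty for $V=\emptyset$ and contractible otherwise.
\end{notation}

\begin{corollary}
The localizations $P_\omega$ form a proper calculus that is finer than each $P_n$.
\end{corollary}

\begin{proof}
For admissible $G$, the functor $G^*$ preserves $\omega$-excisive functors.
It also preserves colimits and dense monomorphisms, hence local equivalences.
By Lemma~\ref{lem:retraction} with $T=T_n$, each $n$-excisive functor is a sheaf.
Finally $P_\omega$ is not the identity since it inverts $J\to*$.
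\end{proof}

\subsection{The finest calculus}

The value of $LF$ at $X$ is the value of $L(F(X\star-))$ at $\emptyset$, so a calculus is determined by what it does on $\Fin$.
The same use of the join, and of the maps $J_n\to *$, underlies the construction of $P_n$ in \cite{ABFJ26}.
Here we exploit that there is no subobject of the terminal functor strictly between $J$ and $*$.

\begin{theorem}\label{thm:finest}
Let $L$ be a calculus other than the identity.
\begin{enumerate}
\item Each $L$-local functor is $\omega$-excisive. That is, $P_\omega$ is finer than $L$.
\item If $L$-local functors are closed under sequential colimits, then $L$ has finite degree.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $(LJ)(\emptyset)$ is empty.
A functor $A\colon\Fin\to\Spc$ with $A(\emptyset)$ empty maps to $J$, so $(LA)(\emptyset)$ is empty too.
By Lemma~\ref{lem:whitehead}, each local equivalence on $\Fin$ is then an equivalence at $\emptyset$.
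For any $F\colon\C\to\Spc$ and $X\in\C$ this applies to $F(X\star-)\to(LF)(X\star-)$ and shows that $F(X)\to(LF)(X)$ is an equivalence.
So $L$ is the identity, contrary to our assumption.

Thus $(LJ)(\emptyset)$ is non-empty.
As $LJ\to*$ is a monomorphism by left exactness, we get $LJ\simeq*$.
If $F\colon\C\to\Spc$ is local, then so is $F(X\star-)$, and hence
\[ F(X)\simeq\Map(*,F(X\star-))\longrightarrow\Map(J,F(X\star-))\simeq\lim_UF(X\star U) \]
is an equivalence, where $U$ ranges over the non-empty finite subsets of $\NN$.
Now Lemma~\ref{lem:retraction} and Proposition~\ref{prop:sheaf} give a).

In the situation of b) we have $\colim_nLJ_n\simeq LJ\simeq*$.
So $(LJ_n)(\emptyset)$ is non-empty for some $n$, and there is a map $s\colon*\to LJ_n$.
For each domain $\C$ and each local $F\colon\C\to\Spc$, the maps
\[ T_nF(X)\simeq\Map(J_n,F(X\star-))\xleftarrow{\ \simeq\ }\Map(LJ_n,F(X\star-))\xrightarrow{\ s^*\ }F(X) \]
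are natural in $X$.
They define a retraction of $t_n$, because $*\to LJ_n\to*$ is the identity.
By Fact~\ref{fact:Pn}, the functor $F$ therefore takes each strongly cocartesian $(n+1)$-cube to a retract of a cartesian cube, and so it is $n$-excisive.
\end{proof}

\begin{corollary}\label{cor:detect}
Let $L$ be a proper calculus.
A map $f$ is a local equivalence if and only if $f(*)$ is an equivalence and all $f_{X,x}$ are local equivalences.
An $\omega$-excisive functor $F$ is local if and only if all $F_{X,x}$ are local.
\end{corollary}

\begin{proof}
Let $g$ be a map of $\omega$-excisive functors such that $g(*)$ and all $g_{X,x}$ are equivalences.
Then $g(X\star U)$ is an equivalence for each non-empty finite set $U$, as one sees by choosing a base point of $U$.
Hence so is the limit $g(X)$ of these maps.
By Theorem~\ref{thm:finest} this applies to $g=Lf$ and to $g\colon F\to LF$, and both statements follow from Lemma~\ref{lem:constant}.
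\end{proof}

\subsection{Shapes of arbitrary size}

We need only the following from \cite{Sto}.
A \emph{full shape} is, in particular, a fully faithful map of posets $\sigma\colon\mathcal P\to\mathcal Q$ that preserves an initial object $0$.
It is \emph{non-inane} if each $q\ne0$ lies above some $\sigma(p)\ne0$.
A functor is \emph{$\sigma$-excisive} if it sends left Kan extensions along $\sigma$ to limit diagrams.
One non-inane full shape is the \emph{countable cube}, the inclusion of the subsets with at most one element into the power set of $\NN$ (see \cite[Section 6]{Sto}).

\begin{proposition}\label{prop:shapes}
Let $\kappa>2^{\aleph_0}$ be a regular cardinal and $\C$ a domain with $\kappa$-small colimits.
If $F\colon\C\to\Spc$ is $\sigma$-excisive for a $\kappa$-small non-inane full shape $\sigma$, then it is $\omega$-excisive.
For the countable cube the converse holds too.
\end{proposition}

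\begin{proof}
Let $D_q(X)$ be the value at $q$ of the left Kan extension of the $\mathcal P$-indexed diagram that is $X$ at $0$ and terminal elsewhere.
As $\sigma$ is fully faithful, we have $D_0(X)\simeq X$ and $D_{\sigma(p)}(X)\simeq*$ for $p\ne0$.
So $X\to D_q(X)$ factors through $*$ for all $q\ne0$, and Lemma~\ref{lem:retraction} applies.
For the last statement note that the non-empty finite subsets of a non-empty set form a filtered poset.
Hence the limit over the non-empty subsets of $\NN$ can be computed over the finite ones.
\end{proof}

\section{Calculi of finite degree}\label{sec:finite}

We first build a calculus from a sequence of localizations of spectra, and then extract such a sequence from an arbitrary proper calculus.

\subsection{The calculus of a chain}

\begin{definition}
A \emph{chain} is a sequence $\ell=(\ell_m)_{m\ge1}$ of exact localizations of $\Sp$ with $\ker\ell_1\subseteq\ker\ell_2\subseteq\cdots$.
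A map $f$ in $\Fun(\C,\Spc)$ is an \emph{$\ell$-equivalence} if $f(*)$ is an equivalence and $\ell_m\partial_m(f_{X,x})$ is an equivalence for all $m$, $X$, and $x$.
A functor $H\colon\C\to\Sp$ is \emph{$\ell$-acyclic} if it is reduced and $P_mH$ takes values in $\ker\ell_m$ for all $m\ge1$.
\end{definition}

Each $\ker\ell_m$ is closed under colimits and finite limits, hence under tensoring with any spectrum.
Since $P_m$ preserves colimits of functors to $\Sp$, the $\ell$-acyclic functors are closed under colimits.

\begin{remark}\label{rem:pointed}
If $\C=\Fin_*$, then $j_X(Y)\simeq\Sigma X\wedge Y$.
For reduced $F$, Fact~\ref{fact:cross} then gives $\partial_m(F\circ j_X)\simeq\partial_mF\otimes\Sigma^\infty(\Sigma X)^{\wedge m}$.
So a map $g$ of reduced functors on $\Fin_*$ is an $\ell$-equivalence if and only if all $\ell_m\partial_mg$ are equivalences.
In particular $\Omega^\infty\mu_m(A)\to*$ is an $\ell$-equivalence if and only if $A\in\ker\ell_m$, and so the $\ell$-equivalences determine $\ell$.
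\end{remark}

The definition of an $\ell$-equivalence is adapted to finite limits.
The next lemma gives a description that is adapted to colimits.

\begin{lemma}\label{lem:homology}
A map $f$ of reduced functors $\C\to\Spc$ is an $\ell$-equivalence if and only if $H=\cofib(\Sigma^\infty_+f)$ is $\ell$-acyclic.
\end{lemma}

\begin{proof}
The spectrum $P_mH(X)\simeq T_mP_mH(X)$ is a finite limit of values of $P_m(H\circ j_X)$.
So $H$ is $\ell$-acyclic if and only if all $H\circ j_X$ are.
By Facts~\ref{fact:layers} and~\ref{fact:cross}, and since the kernels increase, this means that $\partial_m(H\circ j_X)\in\ker\ell_m$ for all $m$ and $X$.
It remains to show, for a map $g$ of reduced functors on $\Fin_*$, that all $\ell_m\partial_mg$ are equivalences if and only if all $\ell_m\partial_m(\Sigma^\infty g)$ are.
This follows by induction on $m$ from the next statement.

\begin{claim}
If $\ell_m$ inverts $\partial_lg$ for all $l<m$, then $\ell_m\cofib(\partial_mg)\simeq\ell_m\cofib(\partial_m\Sigma^\infty g)$.
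\end{claim}

By Fact~\ref{fact:chain}, the map $\partial_m\Sigma^\infty g$ is the realization of a simplicial map $b_\bullet$, where $b_q$ is the arity $m$ part of $(\partial_*\id)^{\circ q}\circ\partial_*g$.
Since $\partial_1\id$ is the sphere spectrum, $b_q$ is the sum of $\partial_mg$ and of maps $\id_A\otimes\partial_{l_1}g\otimes\dots\otimes\partial_{l_k}g$ with all $l_i<m$.
The iterated degeneracy $b_0\to b_q$ is the inclusion of the first summand, and $\ell_m$ inverts all other summands.
Hence the simplicial spectrum $\ell_m\cofib(b_\bullet)$ is constant with value $\ell_m\cofib(\partial_mg)$, which proves the claim.
\end{proof}

\begin{proposition}\label{prop:existence}
For each chain $\ell$ there is a proper calculus $P_\ell$ whose local equivalences are the $\ell$-equivalences.
\end{proposition}

\begin{proof}
We verify the hypotheses of Fact~\ref{fact:loc}.
The $\ell$-equivalences contain the equivalences and have the two-out-of-three property.
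They are stable under base change, because passing to fibers, $j_X^*$, $\partial_m$, and $\ell_m$ all preserve pullbacks.

Let $f\colon F\to F'$ be a colimit of $\ell$-equivalences $f^i\colon F^i\to F'^i$.
Then $f(*)$ is an equivalence.
Given $x\in F(*)$, let $B_i$ be the fiber of $F^i(*)\to F(*)$ over $x$.
Colimits of spaces are universal, so
\[ f_x\simeq\colim_i\ \colim_{y\in B_i}f^i_y . \]
By Lemma~\ref{lem:homology} the map $f_x$ is an $\ell$-equivalence, and hence so is $f$.

Each $\ell$-equivalence $f$ is the colimit of the $\ell$-equivalences $f_x$.
Among maps of reduced functors, the $\ell$-equivalences are those inverted by the set of accessible functors $\ell_m\partial_mj_X^*$, so they are generated under colimits by a set.
We obtain a left exact localization $P_\ell$ for each domain.

Let $G\colon\C\to\C'$ be admissible.
As $(G^*F)_{X,x}\simeq F_{G(X),x}$, the functor $G^*$ preserves $\ell$-equivalences.
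To see that it preserves local objects, we show that $G_!f$ is an $\ell$-equivalence whenever $f$ is.
We may assume that $f$ is a map of reduced functors.
Then so is $G_!f$, since $(G_!F)(*)\simeq\colim_\C F\simeq F(*)$.
By Lemma~\ref{lem:homology} it is enough that $G_!$ preserves $\ell$-acyclic functors $H$.
Because $G^*$ preserves $m$-excisive functors, we have $P_mG_!H\simeq P_mG_!P_mH$.
The values of the right-hand side are built from those of $P_mH$ by colimits and finite limits, so they lie in $\ker\ell_m$.

Finally $P_\ell$ is proper, since it inverts $J\to*$ but not $\emptyset\to*$.
\end{proof}

\begin{lemma}\label{lem:local}
If $H\colon\Fin_*\to\Sp$ is $m$-excisive and has $\ell_m$-local values, then $\Omega^\infty H$ is $P_\ell$-local.
Moreover $\Omega^\infty\mu_m(A)$ is $P_\ell$-local if and only if $A$ is $\ell_m$-local.
\end{lemma}

\begin{proof}
It suffices to test locality on $\ell$-equivalences $f$ of reduced functors.
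With $K=\cofib(\Sigma^\infty_+f)$, the mapping spectrum from $K$ to $H$ agrees with the one from $P_mK$ to $H$.
This vanishes because $P_mK$ takes values in $\ker\ell_m$.
It follows that $\Omega^\infty\mu_m(A)\to\Omega^\infty\mu_m(\ell_mA)$ is an $\ell$-equivalence with local target.
Passing to $\partial_m$, we see that it is an equivalence exactly when $A\to\ell_mA$ is one.
\end{proof}

\subsection{The chain of a calculus}

\begin{proposition}\label{prop:chain}
Let $L$ be a proper calculus.
There is a unique chain $\ell$ such that a map $f$ is an $\ell$-equivalence if and only if $L$ inverts $P_nf$ for all $n$.
Furthermore $L$ is finer than $P_\ell$.
\end{proposition}

\begin{proof}
Uniqueness was noted in Remark~\ref{rem:pointed}.
For existence we work on $\Fin_*$.
Both $L$ and the inclusion of its local objects are left exact, so they induce, levelwise, an adjunction on spectrum objects.
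This yields an exact localization $L^{\mathrm{st}}$ of $\Fun(\Fin_*,\Sp)$ with
\[ \Omega^\infty\Sigma^kL^{\mathrm{st}}H\simeq L\Omega^\infty\Sigma^kH \]
for all $k$.
Let $\mathcal N$ be its kernel.
By the displayed formula, $\mathcal N$ is closed under restriction along admissible endofunctors of $\Fin_*$.
The formula also shows that $H$ is local if and only if all $\Omega^\infty\Sigma^kH$ are.
So $\mathcal N$ is generated, under colimits and desuspensions, by the $\cofib(\Sigma^\infty_+f)$ with $f$ a local equivalence.
As $L$ preserves products, it follows that $\mathcal N$ is closed under objectwise tensor product with any $\Sigma^\infty_+F$, and hence with $Y\mapsto\Sigma^\infty Y$.

The functor $L^{\mathrm{st}}\mu_m$ from $\Sp$ to the local objects preserves colimits.
By Fact~\ref{fact:loc} there is an exact localization $\ell_m$ of $\Sp$ with
\[ \ker\ell_m=\{A\mid\mu_m(A)\in\mathcal N\}. \]
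The closure under tensor products just established shows that $\ell$ is a chain.

\begin{claim}
Let $A$ be a spectrum with an action of $\Sigma_m$, and $H=\mu_m(A)_{h\Sigma_m}$.
Then the conditions $A\in\ker\ell_m$, $H\in\mathcal N$, and $L\Omega^\infty H\simeq*$ are equivalent.
\end{claim}

The first condition implies the second since $\mathcal N$ is closed under colimits.
The second implies the first since, by Fact~\ref{fact:cross}, the functor $\mu_m(A)$ is a finite limit of restrictions of $H$ along admissible functors.
The second clearly implies the third.
Now assume that $L\Omega^\infty\Sigma^kH\simeq*$ and set $B=L\Omega^\infty\Sigma^{k+1}H$.
This is a pointed functor with $\Omega B\simeq*$, so $*\to B$ is a monomorphism.
It is dense by Lemma~\ref{lem:constant}, and its source and target are sheaves by Theorem~\ref{thm:finest}.
Hence $B\simeq*$.
By induction on $k$ the third condition implies the second, and the claim is proved.

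We turn to the asserted description of the $\ell$-equivalences.
We have $(P_nF)_{X,x}\simeq P_n(F_{X,x})$.
By Corollary~\ref{cor:detect} it is therefore enough to show, for a map $g$ of reduced functors on $\Fin_*$, that all $\ell_m\partial_mg$ are equivalences if and only if $L$ inverts all $P_ng$.
Let $A_m$ be the fiber of $\partial_mg$, so that $H_m=\mu_m(A_m)_{h\Sigma_m}$ is the fiber of the map $\mathbf D_mg$ of Fact~\ref{fact:layers}.

If $L$ inverts $P_mg$ and $P_{m-1}g$, then it inverts the map $\Omega^\infty\mathbf D_mg$ on fibers.
Hence $L\Omega^\infty H_m\simeq*$, and $A_m\in\ker\ell_m$ by the claim.
Conversely, if $A_m\in\ker\ell_m$ for all $m$, then $H_m\in\mathcal N$, so that $L$ inverts $\Omega^\infty\Sigma\mathbf D_mg$.
The fiber sequences of Fact~\ref{fact:layers} then show inductively that $L$ inverts all $P_ng$.

For the last statement, note that the local equivalences of $L$ are closed under colimits, finite limits, and restriction along $-\star U$.
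So if $L$ inverts $f$, then it inverts each $P_nf$.
\end{proof}

\subsection{Proof of the classification}

Recall that an exact localization of $\Sp$ is \emph{smashing} if its local objects are closed under filtered colimits, or equivalently under all colimits.

\begin{theorem}\label{thm:classification}
Let $n\ge0$.
\begin{enumerate}
\item The assignment $\ell\mapsto P_\ell$ is a bijection from the chains with $\ell_{n+1}=0$ to the non-trivial calculi of degree at most $n$.
\item For such a chain, $P_\ell$ is finitary if and only if all $\ell_m$ are smashing.
In this case a functor is $P_\ell$-local if and only if it is $n$-excisive and its $m$-th derivatives are $\ell_m$-local for all $m$.
\item Each proper finitary calculus arises as in b), for some $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) If $\ell_{n+1}=0$, then $F\to P_nF$ is an $\ell$-equivalence for all $F$.
So a $P_\ell$-local functor $F$ is a retract of $P_nF$, and $P_\ell$ has degree at most $n$.
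The assignment is injective by Remark~\ref{rem:pointed}.
Let $L$ be non-trivial of degree at most $n$.
It is proper, since $J$ is not a sheaf and hence not $n$-excisive; let $\ell$ be its chain.
As $L$ inverts all maps $F\to P_nF$, it inverts $f$ if it inverts $P_nf$.
So Proposition~\ref{prop:chain} gives $L=P_\ell$.
We have $\ell_{n+1}=0$ because $P_n\Omega^\infty\mu_{n+1}(A)\simeq*$ for all $A$.

b) If $P_\ell$ is finitary, then each $\ell_m$ is smashing by Lemma~\ref{lem:local}.
Conversely assume that all $\ell_m$ are smashing.
It is enough to establish the description of the local functors, because the class so described is closed under filtered colimits.
By Corollary~\ref{cor:detect} this reduces to the following: a reduced $m$-excisive functor $F$ on $\Fin_*$ is local if and only if $\partial_lF$ is $\ell_l$-local for all $l\le m$.

We argue by induction on $m$, the case $m=0$ being clear.
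If $F$ is local, then $\Omega^\infty\mu_m(\partial_mF)$ is local by Fact~\ref{fact:cross}, so $\partial_mF$ is $\ell_m$-local by Lemma~\ref{lem:local}.
For both implications we may thus assume that $\partial_mF$ is $\ell_m$-local.
Since $\ell_m$ is smashing, $\mathbf D_mF$ then has $\ell_m$-local values, and the base of the fiber sequence
\[ F\longrightarrow P_{m-1}F\longrightarrow\Omega^\infty\Sigma\mathbf D_mF \]
is local by Lemma~\ref{lem:local}.
By the induction hypothesis it remains to see that $F$ is local if and only if $P_{m-1}F$ is.
One direction is immediate.
If $F$ is local, compare the fiber sequence with its image under $P_\ell$.
The comparison is an equivalence on fibers and on bases, so $P_{m-1}F\to P_\ell P_{m-1}F$ is an equivalence on all derivatives.
Its source and target are reduced and excisive of finite degree, so it is an equivalence by Fact~\ref{fact:layers}.

c) This follows from Theorem~\ref{thm:finest} and the first two parts.
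\end{proof}

\begin{corollary}\label{cor:unique}
Let $\mathbb S$ be the sphere spectrum.
Then $P_n$ is the only finitary calculus $L$ for which $\Omega^\infty\mu_n(\mathbb S)$ is local and $L\Omega^\infty\mu_{n+1}(\mathbb S)\simeq*$.
\end{corollary}

\begin{proof}
Such a calculus is proper, so it is $P_\ell$ for a chain of smashing localizations.
By Remark~\ref{rem:pointed} we have $\ell_{n+1}\mathbb S=0$, hence $\ell_{n+1}=0$.
If $n\ge1$, then $\mathbb S$ is $\ell_n$-local by Lemma~\ref{lem:local}.
So $\ell_n$ is the identity, and with it all $\ell_m$ for $m\le n$.
Thus the local functors are the $n$-excisive ones.
\end{proof}

\section{Beyond the Taylor tower}\label{sec:beyond}

By Theorem~\ref{thm:finest}, a proper calculus that is finer than all $P_n$ lies between $P_\omega$ and the Taylor tower.
The goal of this section is to show that there is a great deal of room there.

\subsection{Cubes of growing size}

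\begin{definition}
A \emph{growth sequence} is a sequence $\nu=(n_k)_{k\ge1}$ of positive integers tending to infinity.
Its \emph{counting function} is $N_\nu(z)=\#\{k\mid n_k<z\}$.
For $1\le a\le b$ we set
\[ T^\nu_{a,b}=T_{n_a}\circ T_{n_{a+1}}\circ\dots\circ T_{n_{b-1}}
\qquad\text{and}\qquad
\Psi^\nu_a=\colim_{b\ge a}T^\nu_{a,b}, \]
where $T^\nu_{a,a}=\id$ and the transition maps are $T^\nu_{a,b}(t_{n_b})$.
A map $f$ is a \emph{$\nu$-equivalence} if $\Psi^\nu_af$ is an equivalence for all $a$.
We drop the superscript when it is clear.
\end{definition}

We do not claim that the functors $\Psi_a$ are localizations.
To obtain one we imitate the spectrification of sequential prespectra (cf.\ \cite{Hov}), with $T_{n_a}$ in place of the loop functor.

\begin{proposition}\label{prop:Pnu}
For each growth sequence $\nu$ there is a proper calculus $P_\nu$ whose local equivalences are the $\nu$-equivalences.
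It is finer than each $P_n$.
\end{proposition}

\begin{proof}
Fix a domain $\C$.
Let $\mathcal T$ be the $\infty$-category of sequences $E=(E_a)_{a\ge1}$ in $\Fun(\C,\Spc)$ equipped with maps $E_a\to T_{n_a}E_{a+1}$.
Colimits in $\mathcal T$ are computed levelwise.
Let $\mathcal T_0\subseteq\mathcal T$ be the full subcategory where all structure maps are equivalences.
Each $T_n$ preserves limits and filtered colimits, so $\mathcal T_0$ is presentable by Fact~\ref{fact:loc}.
For $E'\in\mathcal T$ and $E\in\mathcal T_0$ we have
\begin{equation}\label{eq:maps}
\Map_{\mathcal T}(E',E)\simeq\lim_a\Map(E'_a,E_a),
\end{equation}
where $g\colon E'_{a+1}\to E_{a+1}$ is sent to $E'_a\to T_{n_a}E'_{a+1}\to T_{n_a}E_{a+1}\simeq E_a$.
For $E\in\mathcal T_0$ we let $E_\infty$ be the limit of the tower of maps $E_{a+1}\to T_{n_a}E_{a+1}\simeq E_a$.

Given a functor $F$ and $b\ge1$, define $F^{(b)}\in\mathcal T$ to be $T_{a,b}F$ in levels $a\le b$ and $F$ in levels $a\ge b$.
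Its structure maps are identities for $a<b$ and $t_{n_a}$ for $a\ge b$.
The transition maps define maps $F^{(b)}\to F^{(b+1)}$, which are identities in all levels above $b$.
The colimit $\Psi F=\colim_bF^{(b)}$ has terms $\Psi_aF$, and it lies in $\mathcal T_0$ because each $T_n$ preserves sequential colimits.
By \eqref{eq:maps} we get, for $E\in\mathcal T_0$,
\[ \Map(\Psi F,E)\simeq\Map(F^{(1)},E)\simeq\lim_a\Map(F,E_a)\simeq\Map(F,E_\infty). \]
Thus $\Psi\colon\Fun(\C,\Spc)\to\mathcal T_0$ is a left adjoint, and the $\nu$-equivalences are the maps it inverts.
They are stable under base change since each $\Psi_a$ is left exact.
By Fact~\ref{fact:loc} they are the local equivalences of a left exact localization $P_\nu$.

Let $G$ be admissible.
Then $G^*$ commutes with all $T_n$, so it preserves $\nu$-equivalences.
For the same reason $G^*(E_\infty)\simeq(G^*E)_\infty$.
By the adjunction, $f$ is a $\nu$-equivalence if and only if $\Map(f,E_\infty)$ is an equivalence for all $E$.
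Hence $G_!$ preserves $\nu$-equivalences, and $G^*$ preserves local objects.

If $F$ is $n$-excisive, then $F\to T_{n_a}F$ is an equivalence for large $a$.
So $F\simeq(\Psi F)_\infty$, which is local.
Finally $P_\nu$ is not the identity: it inverts $J\to*$ since $T_nJ\simeq*$ for all $n$.
\end{proof}

\begin{lemma}\label{lem:monotone}
Let $\nu=(n_k)$ and $\nu'=(n'_k)$ be growth sequences with $n_k\le n'_k$ for all large $k$.
Then $P_{\nu'}$ is finer than $P_\nu$.
\end{lemma}

\begin{proof}
Let $f$ be a $\nu'$-equivalence and $u$ a map between compact objects of $\Fun(\C,\Spc)$.
We show that each commutative square $u\to\Psi^\nu_af$ has a diagonal filler.
Taking for $u$ the projections $h_X\times S^{k}\to h_X$, with $k\ge-1$, then shows that $\Psi^\nu_af$ is an equivalence.

By compactness the square factors through $T^\nu_{a,b}f$, for some $b$ so large that $n_k\le n'_k$ for all $k\ge b$.
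The functor $T^\nu_{a,b}$ preserves limits and filtered colimits, so it has a left adjoint $\lambda$ that preserves compact objects.
The adjoint square $\lambda u\to f$ has a filler after composition with $f\to\Psi^{\nu'}_bf$, whose target is an equivalence.
By compactness it has one after composition with $f\to T^{\nu'}_{b,c}f$ for some $c$.
Restriction to smaller cubes gives a map $T^{\nu'}_{b,c}\to T^\nu_{b,c}$ under the identity, so $\lambda u\to T^\nu_{b,c}f$ has a filler.
Hence so does its adjoint $u\to T^\nu_{a,c}f$, and with it the original square.
\end{proof}

\subsection{A flat functor}

Let $\mathcal M$ be the $\infty$-category of $\FF_2$-module spectra, with tensor products taken over $\FF_2$.
The functor $\Omega^\infty\colon\mathcal M\to\Spc$ commutes with $T_n$, $P_n$, and $\Psi_a$.
We write $M_m\colon\Fin_*\to\mathcal M$ for $\mu_m(\FF_2)$, which sends $Y$ to the reduced chains on $Y^{\wedge m}$.

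\begin{definition}
A functor $\Fin_*\to\mathcal M$ has \emph{type $(m,d)$} if it is built by finitely many extensions from the functors $\Omega^jM_m$ with $0\le j\le d$.
\end{definition}

\begin{lemma}\label{lem:type}
Let $H$ have type $(m,d)$ with $m \ge 1$, let $\nu$ be a growth sequence, and let $Y\in\Fin_*$.
\begin{enumerate}
\item We have $P_nH\simeq0$ for $n<m$.
\item The module $(T_{a,b}H)(S^0)$ is perfect, with homotopy in degrees at most $mN_\nu(m)$.
\item The module $(\Psi_aH)(Y)$ has homotopy in degrees at least $\frac m2\big(N_\nu(\frac m2)-a\big)-d$.
\item Let $C_2$ act trivially on $Y$ and by the swap on $Y\wedge Y$.
Then the diagonal induces an equivalence of Tate constructions $H(Y)^{tC_2}\to H(Y\wedge Y)^{tC_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constructions involved are exact in $H$, so we may assume that $H=M_m$ and $d=0$.
Then a) holds since $M_m$ is $m$-homogeneous.

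For a non-empty finite set $U$ we have $Y\star U\simeq Y\wedge(S^0\star U)$, and $S^0\star U$ is a wedge of $|U|-1$ circles.
So the K\"unneth theorem gives
\[ T_nM_m\simeq\Theta_{n}\otimes M_m,\qquad\text{where}\quad\Theta_{n}=\lim_{\emptyset\ne U\subseteq\{0,\dots,n\}}M_m(S^0\star U). \]
The terms of this limit are perfect and concentrated in degree $m$, and the nerve of the indexing poset has dimension $n$.
Hence $\Theta_n$ is perfect, with homotopy in degrees from $m-n$ to $m$.
If $n\ge m$, then $\Theta_n\simeq\FF_2$ because $M_m$ is $n$-excisive.
Now $T_{a,b}M_m\simeq\big(\bigotimes_{a\le k<b}\Theta_{n_k}\big)\otimes M_m$, and only the factors with $n_k<m$ contribute.
This gives b).
All factors are connective, and for large $b$ at least $N_\nu(\frac m2)-a$ of them have $m-n_k>\frac m2$.
This gives c).

For d), model $Y$ by a finite pointed simplicial set.
The diagonal identifies $Y^{\wedge m}$ with the fixed points of $(Y\wedge Y)^{\wedge m}$.
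So its cofiber is built from finitely many free $C_2$-cells, and the Tate construction of the chains on this cofiber vanishes.
\end{proof}

Part d) is the classical localization theorem of Smith theory.
It implies that the diagonal maps $H(Y)$ injectively, on homotopy groups, into the homotopy fixed points of $H(Y\wedge Y)$.
The idea of the next construction is to cut these homotopy fixed points off at a finite skeleton of $BC_2$.
This makes the target homogeneous of twice the degree, while keeping as much of the injectivity as we need.

\begin{construction}
For $H\colon\Fin_*\to\mathcal M$ and $e\ge0$, regard $H(Y\wedge Y)$ as a diagram indexed by $BC_2=\RP^\infty$ and set
\[ (\Gamma_eH)(Y)=\lim_{\RP^e}H(Y\wedge Y). \]
There is a natural map $H\to\Gamma_eH$, given by
\[ H(Y)\longrightarrow H(Y)^{hC_2}\longrightarrow H(Y\wedge Y)^{hC_2}\longrightarrow\lim_{\RP^e}H(Y\wedge Y). \]
If $H$ has type $(m,d)$, then $Y\mapsto H(Y\wedge Y)$ has type $(2m,d)$, and the skeletal filtration of $\RP^e$ shows that $\Gamma_eH$ has type $(2m,d+e)$.

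Now let $\nu$ be a growth sequence and put $e_r=2^rN_\nu(2^r)$.
We define
\[ H_0=M_1,\qquad H_r=\Gamma_{e_r}H_{r-1},\qquad F_\nu=\Omega^\infty\colim_rH_r . \]
As $e_1+\dots+e_r\le2^{r+1}N_\nu(2^r)$, the functor $H_r$ has type $(2^r,2^{r+1}N_\nu(2^r))$.
\end{construction}

\begin{theorem}\label{thm:flat}
Let $\nu$ and $\nu'$ be growth sequences.
\begin{enumerate}
\item We have $P_nF_\nu\simeq*$ for all $n$.
\item The space $(\Psi^\nu_1F_\nu)(S^0)$ is not connected. In particular $P_\nu F_\nu\not\simeq*$.
\item If the numbers $N_{\nu'}(2^{r-1})-4N_\nu(2^r)$ are not bounded above, then $P_{\nu'}F_\nu\simeq*$.
\end{enumerate}
\end{theorem}

\begin{proof}
The functors $P_n$ and $\Psi_a$ preserve sequential colimits.
So a) follows from Lemma~\ref{lem:type}~a).
By part c) of the same lemma, $(\Psi^{\nu'}_aH_r)(Y)$ has homotopy in degrees at least
\[ 2^{r-1}\big(N_{\nu'}(2^{r-1})-4N_\nu(2^r)-a\big). \]
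Under the assumption of c) this tends to infinity along a subsequence, for each fixed $a$.
Hence $\Psi^{\nu'}_aF_\nu\simeq*$ for all $a$, which proves c).

For b), fix $b\ge1$ and write $T=T^\nu_{1,b}$.

\begin{claim}
For each $r\ge1$ the map $\pi_0(TH_{r-1})(S^0)\to\pi_0(TH_r)(S^0)$ is injective.
\end{claim}

Set $V=(TH_{r-1})(S^0)$, with the trivial action of $C_2$.
Let $W$ be the value at $S^0$ of $T$ applied to $Y\mapsto H_{r-1}(Y\wedge Y)$, with the action induced by the swap.
Since $T$ commutes with limits, the map in question is $\pi_0$ of
\[ V\longrightarrow V^{hC_2}\longrightarrow W^{hC_2}\longrightarrow\lim_{\RP^{e_r}}W . \]
The equivariant map $V\to W$ is a finite limit of maps $H_{r-1}(Y)\to H_{r-1}(Y\wedge Y)$.
So $V^{tC_2}\to W^{tC_2}$ is an equivalence by Lemma~\ref{lem:type}~d).
The module $V$ is a finite sum of shifts of $\FF_2$, and $\FF_2\to\FF_2^{tC_2}$ is injective on homotopy groups.
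Hence $\pi_0V\to\pi_0W^{tC_2}$ is injective, and therefore so is $\pi_0V\to\pi_0W^{hC_2}$.

The fiber of $W^{hC_2}\to\lim_{\RP^{e_r}}W$ is the limit of a tower with layers $\Omega^jW$ for $j>e_r$.
By Lemma~\ref{lem:type}~b), the module $W$ has homotopy in degrees at most $2^rN_\nu(2^r)=e_r$.
So these layers, and hence the fiber, have homotopy only in negative degrees.
Thus the last map is injective on $\pi_0$ as well, and the claim follows.

Since $H_0$ is $1$-excisive and all $n_k$ are positive, $H_0\to TH_0$ is an equivalence.
By the claim, the generator of $\pi_0H_0(S^0)=\FF_2$ has non-zero image in $\pi_0(T^\nu_{1,b}H_r)(S^0)$ for all $b$ and $r$.
So it has non-zero image in the colimit of these groups, which is $\pi_0(\Psi^\nu_1F_\nu)(S^0)$.
\end{proof}

\subsection{Relation to the Taylor tower}

We can now deduce Theorem~\ref{thm:C}.

\begin{corollary}\label{cor:flat}
On each of $\Fin$ and $\Fin_*$ there is a non-terminal $\omega$-excisive functor $F$ with $P_nF\simeq*$ for all $n$.
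In particular, the functor from the classifying $\infty$-topos of $\infty$-connected objects to formal Goodwillie towers is not conservative.
\end{corollary}

\begin{proof}
Choose any growth sequence $\nu$.
By Theorem~\ref{thm:flat}, the map $F_\nu\to*$ is inverted by all $P_n$ but not by $P_\nu$.
The same holds for its restriction along the admissible functor $S^0\star-\colon\Fin\to\Fin_*$, since this sends $\emptyset$ to $S^0$.
In either case let $F$ be $P_\nu$ of the source.
It is not terminal, it is $\omega$-excisive by Theorem~\ref{thm:finest}, and $P_nF\simeq*$ because $P_\nu$ is finer than $P_n$.

The classifying $\infty$-topos in question is the left exact localization of $\Fun(\Fin,\Spc)$ generated by the monomorphisms that $P_0$ inverts \cite[Section 1.1]{ABFJ23}.
These are the dense monomorphisms, so it consists of the $\omega$-excisive functors.
The functor to formal towers sends $F$ to $(P_nF)_n$, and thus it inverts $F\to*$.
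\end{proof}

\begin{corollary}\label{cor:many}
\leavevmode
\begin{enumerate}
\item For $s>0$ let $\nu(s)=(\lceil k^s\rceil)_{k\ge1}$. If $s<s'$, then $P_{\nu(s')}$ is strictly finer than $P_{\nu(s)}$.
\item The poset of sets of positive integers, ordered by inclusion up to finite sets, embeds into the poset of proper calculi that are finer than all $P_n$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a), note that $N_{\nu(s)}(z)$ is asymptotic to $z^{1/s}$.
So $N_{\nu(s)}(2^{r-1})-4N_{\nu(s')}(2^r)$ tends to infinity, and Lemma~\ref{lem:monotone} and Theorem~\ref{thm:flat} apply.

For b), let $S$ be a set of positive integers.
Let $\nu_S$ consist of consecutive blocks, where the $i$-th block has $5^i$ terms, all equal to $2\cdot4^i$ if $i\in S$ and to $4^i-1$ otherwise.
If $S\setminus S'$ is finite, then $P_{\nu_{S'}}$ is finer than $P_{\nu_S}$ by Lemma~\ref{lem:monotone}.
For $i\in S\setminus S'$ and $c=\sum_{1\le j<i}5^j<5^i/4$ we have
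\[ N_{\nu_{S'}}(4^i)-4N_{\nu_S}(2\cdot4^i)=(c+5^i)-4c>5^i/4 . \]
So if $S\setminus S'$ is infinite, then Theorem~\ref{thm:flat} provides a map that is inverted by $P_{\nu_{S'}}$ but not by $P_{\nu_S}$.
\end{proof}

Next we show that the finiteness hypothesis of \cite[Theorem B]{Sto} cannot be removed.

\begin{corollary}\label{cor:graph}
Let $\kappa>2^{\aleph_0}$ be regular and $\C$ a domain with $\kappa$-small colimits.
Restricted to the $\kappa$-small non-inane full shapes, the Taylor graph of $F\colon\C\to\Spc$ has limit $P_\omega F$.
If $\C$ is the $\infty$-category of $\kappa$-small pointed spaces, there is an $F$ for which this limit is not terminal although the whole Taylor tower is.
\end{corollary}

\begin{proof}
The $\sigma$-excisive functors are the local objects for a set of maps, so all the approximations exist.
The Taylor graph has an arrow from the $\tau$-excisive approximation to the $\sigma$-excisive one exactly when $\sigma$-excisive implies $\tau$-excisive \cite[Section 7]{Sto}.
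By Proposition~\ref{prop:shapes} the countable cube is therefore an initial object of the indexing category, and its vertex is $P_\omega F$.

For the second statement let $G\colon\Fin_*\to\C$ be the inclusion and $F=G_!F_\nu$.
The terminal functor on $\Fin_*$ is $h_*$, so $G_!$ preserves it.
Since $G_!$ also preserves $P_n$-equivalences, we have $P_nF\simeq*$.
On the other hand $G^*P_\omega F\simeq P_\omega F_\nu$, which is not terminal as $P_\omega$ is finer than $P_\nu$.
\end{proof}

\begin{remark}
None of this is visible on analytic functors.
Suppose that $F$ is defined on $\Fin$ or $\Fin_*$, and that $g\colon F\to\lim_nP_nF$ is an equivalence on all sufficiently highly connected spaces.
For large $k$ and non-empty finite sets $U_i$, the map $g$ becomes an equivalence after restriction along $-\star U_1\star\dots\star U_k$.
Then so does $Lg$, for any calculus $L$.
If $L$ is proper, $\omega$-excision shows that $Lg$ is an equivalence.
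If moreover $L$ is finer than all $P_n$, we get $LF\simeq\lim_nP_nF$.
This is essentially Eldred's argument \cite{Eld}.
\end{remark}

We have not determined exactly when two growth sequences define the same calculus.
Nor do we know whether finite cubes of growing size suffice to detect everything that a proper calculus can detect.

\begin{question}
If a map is a $\nu$-equivalence for every growth sequence $\nu$, is it inverted by $P_\omega$?
\end{question}

\appendix

\section{Standard facts}\label{sec:facts}

\begin{fact}\label{fact:loc}
Let $W$ be a class of maps in a presentable $\infty$-category.
Assume that $W$ contains the equivalences, has the two-out-of-three property, is closed under colimits of arrows, and is the smallest such class containing some set of maps.
Then $W$ is the class of local equivalences of a localization \cite[Proposition 5.5.4.15]{HTT}.
This localization is left exact if and only if $W$ is stable under base change \cite[Proposition 6.2.1.1]{HTT}.
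The assumptions hold for the maps inverted by a colimit-preserving functor to a presentable $\infty$-category \cite[Proposition 5.5.4.16]{HTT}.

The maps inverted by a set of accessible functors form an accessible subcategory of the arrow category \cite[Proposition 5.4.6.6]{HTT}.
A limit of presentable $\infty$-categories along right adjoints is presentable \cite[Theorem 5.5.3.18]{HTT}.
Sheafification for a Grothendieck topology on a small $\infty$-category is a left exact localization \cite[Section 6.2.2]{HTT}.
\end{fact}

The next three facts are due to Goodwillie \cite{Goo03}; see \cite[Section 6.1]{HA} for the present generality, and \cite{Rez} for the last sentence of the first.
They also hold for functors to $\Sp$, with $\Omega^\infty$ omitted.

\begin{fact}\label{fact:Pn}
On each domain, $P_n$ is a left exact localization that preserves filtered colimits, and its local objects are the $n$-excisive functors.
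An $n$-excisive functor is $(n+1)$-excisive, and $t_n$ is an equivalence on it.
Both $T_n$ and $P_n$ commute with restriction along admissible functors.
For any $F$ and any strongly cocartesian $(n+1)$-cube $D$, the map $F\circ D\to T_nF\circ D$ factors through a cartesian cube.
\end{fact}

\begin{fact}\label{fact:layers}
A reduced functor $F\colon\Fin_*\to\Spc$ lifts uniquely to pointed spaces.
For $m\ge1$ it has a derivative $\partial_mF\simeq\partial_mP_mF$, which is a spectrum with an action of $\Sigma_m$ and vanishes if $F$ is $(m-1)$-excisive.
The functor $\partial_m$ preserves finite limits and filtered colimits, and $\partial_m\Omega^\infty H\simeq\partial_mH$.
With $\mathbf D_mF=\mu_m(\partial_mF)_{h\Sigma_m}$ there are natural fiber sequences
\[ P_mF\longrightarrow P_{m-1}F\longrightarrow\Omega^\infty\Sigma\mathbf D_mF . \]
For a spectrum $A$ with an action of $\Sigma_m$, the functor $\mu_m(A)_{h\Sigma_m}$ is $m$-homogeneous with $m$-th derivative $A$.
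\end{fact}

\begin{fact}\label{fact:cross}
Let $F\colon\Fin_*\to\Spc$ be reduced and $m$-excisive.
Then $\Omega^\infty\mu_m(\partial_mF)$ is the diagonal of the $m$-th cross effect of $F$.
That is, it is the total fiber of an $m$-cube whose vertices are the functors $Y\mapsto F(Y\wedge S_+)$ for $S\subseteq\{1,\dots,m\}$.
\end{fact}

Lastly we use one instance of the chain rule of Arone and Ching \cite{AC11}; see \cite{BB} for an $\infty$-categorical proof.

\begin{fact}\label{fact:chain}
Let $F\colon\Fin_*\to\Spc$ be reduced, and let $\partial_*\id$ be the operad of derivatives of the identity of pointed spaces.
Naturally in $F$, the symmetric sequence $\partial_*(\Sigma^\infty F)$ is the realization of the bar construction $B_\bullet(\mathbf 1,\partial_*\id,\partial_*F)$, where $\mathbf 1$ is the unit of the composition product.
\end{fact}

\end{document}
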